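\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\sys}{\operatorname{sys}}
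\newcommand{\dd}{\,\mathrm{d}}

\title[Expanding Curves in Moduli Spaces]{Equidistribution of Expanding Curves in Moduli Spaces of Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Translation surfaces, Teichm\"uller flow, equidistribution, Birkhoff genericity, Lyapunov exponents, interval exchanges}
\subjclass[2020]{37D40; 32G15; 37A17; 37E05}

\begin{document}

\begin{abstract}
We extend the theory of expanding translates of curves from homogeneous spaces to strata of translation surfaces. Take any $C^1$ curve in any stratum. At parameters satisfying an open positivity condition, the horizontal periods of the curve and their derivative are the periods of a second translation surface. We prove that at almost every such parameter the Teichm\"uller geodesic is Birkhoff and Oseledets generic for the affine measure on the $\SL_2(\R)$-orbit closure of this second surface. No analyticity or curvature is assumed, and positivity is necessary wherever the curve has a non-zero horocyclic component. For curves inside one $\SL_2(\R)$-orbit this is the theorem of Chaika and Eskin. We apply the result to curves of interval exchanges, including Mahler's curve.\par
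The proof uses the measure classification of Eskin and Mirzakhani, together with a transversality argument that takes the place of linearization.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Margulis \cite{Mar02} asked how a measure carried by a submanifold of a homogeneous space is distributed after translation by large group elements. For analytic curves pushed by a diagonal flow, Shah \cite{Sha09a,Sha09b} treated hyperbolic manifolds and the space of lattices. P.~Yang \cite{Yan20} then treated all semisimple groups, and showed that the obstructions to equidistribution are algebraic. A finer question is whether almost every individual trajectory issuing from the curve equidistributes. In the space of lattices this has been studied by Solan and Wieser \cite{SW} and by Shah and Yang \cite{SY26}. These works rest on Ratner's theorem and on the linearization method of Dani and Margulis \cite{DM93}.

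Beyond homogeneous spaces, the main setting in which the question arises is the action of $\SL_2(\R)$ on a stratum of translation surfaces. There the theorems of Eskin and Mirzakhani \cite{EM18} and of Eskin, Mirzakhani and Mohammadi \cite{EMM15} play the role of Ratner's. Chaika and Eskin \cite{CE15} deduced that every surface is Birkhoff and Oseledets generic in almost every direction. Their curve is a circle inside one $\SL_2(\R)$-orbit.

A one-parameter family of interval exchanges or of billiards usually cuts across the orbits, and less is known for such curves. Minsky and Weiss \cite{MW14} proved almost sure unique ergodicity along $C^2$ curves satisfying a positivity condition, and Fr\k{a}czek \cite{Fra21} obtained related recurrence criteria. Fr\k{a}czek, Shi and Ulcigrai \cite{FSU18} proved Birkhoff and Oseledets genericity for non-degenerate $C^2$ curves in certain loci of torus covers. They did so by passing to the homogeneous space of affine lattices; see also Zhang \cite{Zha}. We know of no earlier genericity theorem for curves that lie neither in one orbit nor in a homogeneous locus.

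In this article we prove such a theorem for all strata and for $C^1$ curves, and we identify the limit measure.

\subsection{Non-escape of mass}
Let $\cH$ be a connected component of a stratum of translation surfaces of area one. Let $S$ be the underlying surface and $\Sigma\neq\emptyset$ the set of zeros and marked points, and put $H=H^1(S,\Sigma;\R)$. Let $\tH$ be the corresponding space of marked surfaces of arbitrary area. The horizontal and vertical periods define a local homeomorphism
\[
\Phi\colon\tH\longrightarrow H\oplus H,\qquad \Phi(p)=(x,y).
\]
The area of $p$ is $\langle x,y\rangle$, where $\langle\cdot,\cdot\rangle$ is the intersection form pulled back to $H$. The Teichm\"uller and horocycle flows act by
\[
g_t(x,y)=(e^tx,e^{-t}y),\qquad u_r(x,y)=(x+ry,y).
\]
We write $\sys(p)$ for the length of a shortest saddle connection. The sets $\{\sys\geq\epsilon\}$ are compact in $\cH$. We use the same letter for a marked surface of area one and for its image in $\cH$.

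Let $q\colon I\to\tH$ be a $C^1$ curve of surfaces of area one, with periods $(x(s),y(s))$. The horocyclic component of its velocity is
\[
c(s)=\langle x(s),x'(s)\rangle .
\]

\begin{definition}\label{def:positive}
A parameter $s$ is \emph{transverse} if $c(s)\neq0$. It is \emph{positive} if, in addition, the segment from $(x(s),y(s))$ to $(x(s),x'(s)/c(s))$ lifts to a path in $\tH$ starting at $q(s)$. The endpoint of the lift has area one. We call it the \emph{tangent surface} and denote it by $q^*(s)$.
\end{definition}

This is a version of the positivity condition of \cite{MW14}. The positive parameters form an open set. It contains every transverse parameter at which the vertical foliation is uniquely ergodic and has no saddle connection (Lemma~\ref{lem:positive}).

\begin{theorem}[Non-escape of mass]\label{thm:mass}
There is $\theta=\theta(\cH)>0$ such that for every $C^1$ curve $q$ and almost every positive parameter $s$,
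\[
\limsup_{T\to\infty}\frac1T\int_0^T\sys(g_tq(s))^{-\theta}\dd t<\infty .
\]
\end{theorem}

\subsection{Equidistribution}
By \cite{EMM15}, every $\SL_2(\R)$-orbit closure $\cM\subset\cH$ is an affine invariant submanifold, and it carries an ergodic affine probability measure $\nu_\cM$. A surface $p$ is \emph{Birkhoff generic for $\cM$} if
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(g_tp)\dd t=\int f\dd\nu_\cM\qquad\text{for all } f\in C_c(\cH).
\]
Let $\sigma_1(t)\geq\sigma_2(t)\geq\cdots$ be the singular values of the identity map of $H^1(S;\R)$, taken from the Hodge norm at $p$ to the Hodge norm at $g_tp$. We say that $p$ is \emph{Oseledets generic for $\cM$} if each $t^{-1}\log\sigma_i(t)$ converges to the $i$-th Kontsevich--Zorich exponent of $\nu_\cM$.

The following is our main result.

\begin{theorem}[Genericity]\label{thm:main}
Let $q$ be a $C^1$ curve in $\cH$. For a positive parameter $s$, put
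\[
\cM(s)=\overline{\SL_2(\R)\,q^*(s)} .
\]
\begin{enumerate}[(a)]
\item For almost every positive $s$, the surface $q(s)$ is Birkhoff generic for $\cM(s)$.
\item For almost every positive $s$, the surface $q(s)$ is Oseledets generic for $\cM(s)$.
\item If $s$ is transverse and not positive, then $g_tq(s)$ leaves every compact set as $t\to\infty$.
\end{enumerate}
\end{theorem}

Thus at almost every transverse parameter the geodesic either diverges or equidistributes, and positivity decides which. If $q$ rotates a fixed surface, then every parameter is positive and $q^*=q$, so we recover the theorems of \cite{CE15}.

The obstructions to equidistribution in all of $\cH$ are linear.

\begin{corollary}\label{cor:full}
There is a countable family of proper linear subspaces of $H$, depending only on $\cH$, with the following property. For almost every positive $s$ such that $x(s)$ lies in none of them, $q(s)$ is Birkhoff and Oseledets generic for the Masur--Veech measure $\nu_\cH$.
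\end{corollary}

These subspaces are defined over real number fields, by \cite{Wri14}. For the translates of the parameter measure we obtain the following.

\begin{theorem}[Translated measures]\label{thm:translates}
Suppose that $I$ is bounded and that almost every $s\in I$ is positive. Then there is a set $D\subset[0,\infty)$ of density one such that, for all $f\in C_c(\cH)$,
\[
\lim_{t\to\infty,\ t\in D}\ \int_If(g_tq(s))\dd s=\int_I\Big(\int f\dd\nu_{\cM(s)}\Big)\dd s .
\]
\end{theorem}

For horocycle arcs this is due to Forni \cite{For21}.

\begin{remark}
\begin{enumerate}[(1)]
\item A Lipschitz curve agrees with a $C^1$ curve, together with its derivative, outside a set of arbitrarily small measure. Hence the almost-everywhere statements above hold for all Lipschitz curves.
\item Transversality cannot simply be dropped. On a curve in the stable leaf of a closed geodesic we have $c\equiv0$, and no point is generic. Our results say nothing about parameters with $c(s)=0$.
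\item Theorem~\ref{thm:translates} falls short of its homogeneous counterpart in \cite{Yan20} in one respect: we do not show that $D$ can be taken to be $[0,\infty)$.
\end{enumerate}
\end{remark}

The homogeneous theorems assume analyticity or non-degeneracy in order to keep the curve away from closed orbits. We need neither, because no direction normal to an affine invariant submanifold $\cN$ is neutral for $g_t$. The horizontal distance to a sheet of $\cN$ increases along the flow, and the vertical distance decreases. A sheet can therefore be approached only through a decrease of the vertical distance. On the curve $q^*$ the vertical periods are the derivative of the horizontal ones. So a newly approached sheet is crossed transversally, and very few parameters stay close to it.

\subsection{Interval exchanges and Dirichlet's theorem}
Let $\pi$ be an irreducible permutation of $\{1,\dots,k\}$, where $k\geq2$. Its cone of suspension data is
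\[
\mathcal C_\pi=\Big\{\tau\in\R^k:\ \sum_{i\leq j}\tau_i>0\ \text{ and }\sum_{\pi(i)\leq j}\tau_i<0\ \text{ for }1\leq j<k\Big\}.
\]
For $\lambda\in\R^k_{>0}$ and $\tau\in\mathcal C_\pi$, the polygon construction of \cite{Mas82} gives a translation surface $q(\lambda,\tau)$ with periods $(\lambda,\tau)$. Its vertical flow suspends the interval exchange with permutation $\pi$ and lengths $\lambda$. Let $\cH_\pi$ be the component determined by these surfaces.

Saddle connections satisfy a version of Dirichlet's theorem. Put
\[
\Delta(\cH)=\max_{p\in\cH}\ \min_\sigma\ \max(|x(\sigma)|,|y(\sigma)|),
\]
where $\sigma$ runs over the saddle connections of $p$. Then for every $p\in\cH$ and $Q\geq1$, some $\sigma$ satisfies
\begin{equation}\label{eq:Dirichlet}
|y(\sigma)|\leq\Delta Q,\qquad |x(\sigma)|\leq\Delta/Q
\end{equation}
with $\Delta=\Delta(\cH)$. We call $p$ \emph{improvable} if, for some $\Delta<\Delta(\cH)$, this system is soluble for all large $Q$.

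\begin{theorem}\label{thm:iet}
Let $\lambda\colon I\to\R^k_{>0}$ be a $C^1$ curve such that
\begin{enumerate}[(A)]
\item $\lambda'(s)\in\pm\mathcal C_\pi+\R\lambda(s)$ for almost every $s$;
\item $\lambda(s)$ lies in a given linear hyperplane only for a null set of $s$.
\end{enumerate}
Then for almost every $s$, each suspension $q(\lambda(s),\tau)$ of area one is Birkhoff and Oseledets generic for $\cH_\pi$, and is not improvable. This applies to Mahler's curve $\lambda(s)=(s,s^2,\dots,s^k)$, $s>0$, with $\pi(i)=k+1-i$.
\end{theorem}

Almost sure unique ergodicity on Mahler's curve was proved in \cite{MW14}.

\subsection{Organization of the paper}
Section~\ref{sec:norm} reduces the problem to curves with periods $(x,x')$, and shows that these are close to horocycles at small scales. Section~\ref{sec:mass} proves non-escape of mass, and Section~\ref{sec:inv} proves that limit measures are horocycle invariant. These two sections adapt standard methods.

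Section~\ref{sec:avoid} contains the main new argument, which keeps trajectories away from smaller orbit closures. Section~\ref{sec:Lyap} deals with Lyapunov exponents, and Section~\ref{sec:iet} with interval exchanges.

\section{The sup norm and straightening of curves}\label{sec:norm}

\subsection{The sup norm}
Let $p\in\tH$ have periods $(x,y)$. Following Avila, Gou\"ezel and Yoccoz, put
\[
\|(u,v)\|_p=\sup_\sigma\frac{|(u(\sigma),v(\sigma))|}{|(x(\sigma),y(\sigma))|},\qquad\|u\|_p=\|(u,0)\|_p\qquad(u,v\in H).
\]
Here $\sigma$ runs over the saddle connections of $p$, and $|\cdot|$ is the Euclidean length. We use the following facts from \cite[\S2.2.2]{AGY06} and \cite[Proposition 5.5]{AG13}. These norms depend continuously on $p$ and are equivariant under the mapping class group. They define a complete Finsler metric $d$ on $\tH$, so closed balls are compact. Moreover,
\begin{equation}\label{eq:Lip}
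\sys(p')\leq e^{d(p,p')}\sys(p),\qquad\|w\|_{p'}\leq e^{d(p,p')}\|w\|_p .
\end{equation}

If the segment $\Phi(p)+[0,1]w$ lifts to a path starting at $p$, we write $\exp_p(w)$ for its endpoint. The map $(p,w)\mapsto\exp_p(w)$ is continuous and has an open domain. It satisfies
\begin{equation}\label{eq:equiv}
g_t\exp_p(u,v)=\exp_{g_tp}(e^tu,e^{-t}v),
\end{equation}
each side being defined when the other is.

\begin{lemma}\label{lem:exp}
If $\|w\|_p<1$, then $\exp_p(w)$ is defined, and its distance from $p$ is at most $-\log(1-\|w\|_p)$.
\end{lemma}

\begin{proof}
Let $\ell(\tau)$ be the length of the lift up to time $\tau$, as long as the lift exists. By \eqref{eq:Lip} we have $\ell'\leq\|w\|_pe^{\ell}$, so $\ell(\tau)\leq-\log(1-\tau\|w\|_p)$. By completeness the lift extends to $\tau=1$.
\end{proof}

The flow preserves saddle connections. Hence
\begin{equation}\label{eq:tnorm}
|u|_{p,t}:=e^{-t}\|u\|_{g_tp}=\sup_\sigma\frac{|u(\sigma)|}{|(e^{2t}x(\sigma),y(\sigma))|},
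\end{equation}
and we read off that
\begin{equation}\label{eq:mono}
|u|_{p,t}\text{ is non-increasing in }t,\qquad e^{2t}|u|_{p,t}\text{ is non-decreasing in }t .
\end{equation}

Call $p$ \emph{recurrent} if $g_tp$ returns to some compact subset of $\cH$ at arbitrarily large times. The vertical foliation of a recurrent surface has no saddle connection. It is also uniquely ergodic, by Masur's criterion \cite{Mas92}.

\begin{lemma}\label{lem:contract}
Suppose that the vertical foliation of $p$ is uniquely ergodic and has no saddle connection. If $\langle x,u\rangle=0$, then $|u|_{p,t}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\epsilon>0$, times $t_i\to\infty$ and saddle connections $\sigma_i$ with
\[
|u(\sigma_i)|\geq\epsilon\,|(e^{2t_i}x(\sigma_i),y(\sigma_i))|.
\]
Let $|\sigma_i|$ denote the length of $\sigma_i$. Since $|u(\sigma_i)|\leq\|u\|_p|\sigma_i|$, the direction of $\sigma_i$ tends to the vertical. No saddle connection is vertical, so $|\sigma_i|\to\infty$.

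Orient the $\sigma_i$ upwards, and let $m$ be a weak limit of their normalized length measures. For $f\in C_c^\infty(S\setminus\Sigma)$ we have $\int\partial_yf\dd m=0$. So on $S\setminus\Sigma$ the measure $m$ comes from an invariant transverse measure, and is therefore a multiple of the area.

Represent $u$ by a closed form $\eta$ vanishing near $\Sigma$. Along a subsequence, $u(\sigma_i)/|\sigma_i|$ tends to $\int\eta(\partial_y)\dd m$. This is a multiple of $\langle x,u\rangle=0$, which contradicts $|u(\sigma_i)|\geq\epsilon|\sigma_i|$.
\end{proof}

\begin{lemma}\label{lem:positive}
\begin{enumerate}[(a)]
\item The positive parameters of $q$ form an open set, on which $q^*$ is continuous.
\item Suppose that $s$ is transverse, and that the vertical foliation of $q(s)$ is uniquely ergodic and has no saddle connection. Then $s$ is positive.
\item Suppose that $p$ is recurrent, that $\langle x,v\rangle=0$, and that $p'=\exp_p(0,v)$ is defined. Then $d(g_tp,g_tp')\to0$ as $t\to\infty$.
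\end{enumerate}
\end{lemma}

\begin{proof}
We have $q^*=\exp_q(0,v)$ with $v=x'/c-y$, and (a) follows. This $v$ satisfies $\langle x,v\rangle=0$. In both (b) and (c), Lemma~\ref{lem:contract} shows that the norm of $(0,e^{-t}v)$ at time $t$ tends to zero. Now apply Lemma~\ref{lem:exp} and \eqref{eq:equiv}.
\end{proof}

Part (b) and Masur's criterion prove Theorem~\ref{thm:main}(c).

\subsection{Normalized curves}
A \emph{normalized curve} is a continuous curve $p\colon[0,1]\to\tH$ of surfaces of area one whose periods satisfy
\[
x\in C^1,\qquad y(s)=x'(s).
\]
On a compact interval of positive parameters, take $\int c$ as the new parameter. Then the periods of $q^*$ become $(x,x')$. Applying $g_t$ multiplies the new parameter by $e^{2t}$, so we may assume that its range is $[0,1]$. These changes preserve null sets.

By Lemma~\ref{lem:positive}(c), the orbit of $q(s)$ is asymptotic to that of $q^*(s)$ whenever the latter is recurrent. It is therefore enough to study normalized curves. The idea of using $x'$ as the vertical period is due to Minsky and Weiss \cite{MW14}.

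Fix a normalized curve $p$. Write $p_t(s)=g_tp(s)$, and put
\[
\omega(r)=\sup\{\|y(s')-y(s'')\|_{p(s)}:\ s,s',s''\in[0,1],\ |s'-s''|\leq r\}.
\]
Then $\omega(r)\to0$ as $r\to0$, and
\begin{equation}\label{eq:Taylor}
\|x(s+\xi)-x(s)-\xi y(s)\|_{p(s)}\leq|\xi|\,\omega(|\xi|).
\end{equation}

\begin{lemma}[Straightening]\label{lem:straight}
Let $R>0$. Uniformly for $s,s+\xi\in[0,1]$ with $|\xi|\leq Re^{-2t}$, we have
\[
d\big(p_t(s+\xi),\ u_{e^{2t}\xi}\,p_t(s)\big)\longrightarrow0\qquad(t\to\infty).
\]
\end{lemma}

\begin{proof}
For small $\xi$, the points $u_\xi p(s)$ and $p(s+\xi)$ lie in one period chart. Thus $p(s+\xi)=\exp_{u_\xi p(s)}(w_1,w_2)$. By \eqref{eq:Taylor} and \eqref{eq:Lip}, the norms of $w_1$ and $w_2$ at $u_\xi p(s)$ are $O(|\xi|\omega(|\xi|))$ and $O(\omega(|\xi|))$ respectively.

By \eqref{eq:mono}, the vector $(e^tw_1,e^{-t}w_2)$ has norm $O((R+1)\omega(|\xi|))$ at the point $g_tu_\xi p(s)=u_{e^{2t}\xi}p_t(s)$. The result follows from \eqref{eq:equiv} and Lemma~\ref{lem:exp}.
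\end{proof}

Let $t_n=n\log2$. Let $\cJ_n$ be the partition of $[0,1)$ into intervals of length $4^{-n}=e^{-2t_n}$. Write $\E_n$ for the conditional expectation with respect to $\cJ_n$, and $s_J$ for the left endpoint of an interval $J$.

Horocycles have speed at most one. So we can fix $n_*$ such that for all $n\geq n_*$,
\begin{equation}\label{eq:nstar}
\omega(4^{-n})\leq\tfrac1{16},\qquad d(p_{t_n}(s),p_{t_n}(s'))\leq2\quad\text{whenever }|s-s'|\leq4^{-n}.
\end{equation}

We will use the following law of large numbers twice.

\begin{lemma}\label{lem:lln}
Let $f_n\in L^2[0,1]$ satisfy $\|f_n-\E_{n+k}f_n\|_2\leq C2^{-k}$ for all $n\geq1$ and $k\geq0$. Then $\frac1N\sum_{n\leq N}(f_n-\E_nf_n)\to0$ almost everywhere.
\end{lemma}

\begin{proof}
Write $f_n-\E_nf_n=\sum_{k\geq0}d_{n,k}$, where $d_{n,k}=(\E_{n+k+1}-\E_{n+k})f_n$. For fixed $k$, the $d_{n,k}$ are martingale differences of norm at most $C2^{-k}$. Hence $\sum_nd_{n,k}/n$ converges almost everywhere. By Doob's inequality, the supremum of its partial sums has $L^2$-norm $O(2^{-k})$.

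Summing over $k$, we find that $\sum_n(f_n-\E_nf_n)/n$ converges almost everywhere. Kronecker's lemma finishes the proof.
\end{proof}

\section{Non-divergence of trajectories}\label{sec:mass}

We use a height function, in the manner of Eskin and Masur \cite{EM01} and Athreya \cite{Ath06}. The required inequality comes from the following theorem.

\begin{theorem}[{\cite[Theorem 6.3]{MW02}}]\label{thm:MW}
There are $C,\alpha,\rho_0>0$ with the following property. Let $z\in\cH$, let $\Xi\subset\R$ be a bounded interval, and let $0<\rho\leq\rho_0$. Suppose that each saddle connection has length at least $\rho$ on $u_rz$ for some $r\in\Xi$. Then
\[
|\{r\in\Xi:\sys(u_rz)<\epsilon\}|\leq C(\epsilon/\rho)^\alpha|\Xi|\qquad\text{for all }\epsilon>0 .
\]
\end{theorem}

Put $\beta=\alpha/2$ and $V=\sys^{-\beta}$. A saddle connection of length $\ell$ on $z$ has length at least $e^T\ell/3$ on one of the surfaces $g_Tz$ and $g_Tu_1z$. Apply Theorem~\ref{thm:MW} to $g_Tz$, with $\Xi=[0,e^{2T}]$ and $\rho=\min(\rho_0,e^T\sys(z)/3)$. Integrating the resulting tail bound gives
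\begin{equation}\label{eq:drift}
\int_0^1V(g_Tu_rz)\dd r\leq C_1\big(e^{-\beta T}V(z)+1\big)\qquad(z\in\cH,\ T\geq0).
\end{equation}

\begin{proposition}\label{prop:mass}
For almost every $s$, we have $\limsup_{T\to\infty}\frac1T\int_0^TV(p_t(s))^{1/2}\dd t<\infty$.
\end{proposition}

\begin{proof}
Choose an integer $m$ with $e^{3\beta}C_12^{-\beta m}\leq1/2$. Let $f_k$ be the function equal to $V(p_{t_{km}}(s_J))$ on each $J\in\cJ_{km}$. By \eqref{eq:Lip} and \eqref{eq:nstar}, for large $k$ the functions $f_k$ and $V(p_{t_{km}}(\cdot))$ agree within a factor $e^{2\beta}$.

Let $k$ be large and $s\in J\in\cJ_{km}$, and put $r=4^{km}(s-s_J)$. By Lemma~\ref{lem:straight}, the point $p_{t_{(k+1)m}}(s)$ is within distance one of $g_{t_m}u_rp_{t_{km}}(s_J)$. So \eqref{eq:drift} gives
\[
\E_{km}f_{k+1}\leq\tfrac12f_k+C_2\qquad\text{for all large }k.
\]
In particular the integrals of the $f_k$ are bounded.

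Put $W_k=f_k^{1/2}$. The martingale differences $W_{k+1}-\E_{km}W_{k+1}$ are bounded in $L^2$, so their averages tend to zero almost everywhere. By Jensen's inequality, $\E_{km}W_{k+1}\leq2^{-1/2}W_k+C_2^{1/2}$ for large $k$. Summing over $k$, we get
\[
(1-2^{-1/2})\sum_{k\leq N}W_k\leq C_2^{1/2}N+o(N)
\]
almost everywhere. Finally, $V$ changes by a bounded factor along an orbit segment of length $t_m$.
\end{proof}

In particular, almost every $p(s)$ is recurrent. Theorem~\ref{thm:mass} follows with $\theta=\beta/2$, by Lemma~\ref{lem:positive}(c) and \eqref{eq:Lip}.

\section{Invariance under the horocycle flow}\label{sec:inv}

Let $P=\{g_tu_r\}$ act continuously on a locally compact second countable Hausdorff space $\mathfrak X$. A \emph{limit measure} of $z\in\mathfrak X$ is a weak-$*$ accumulation point of $\frac1T\int_0^T\delta_{g_tz}\dd t$ as $T\to\infty$.

We say that a continuous curve $z\colon[0,1]\to\mathfrak X$ \emph{straightens} if, for all $f\in C_c(\mathfrak X)$ and $R>0$,
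\begin{equation}\label{eq:S}
\sup_{s,\ |\xi|\leq Re^{-2t}}\big|f(g_tz(s+\xi))-f(u_{e^{2t}\xi}\,g_tz(s))\big|\longrightarrow0\qquad(t\to\infty).
\end{equation}
By Lemma~\ref{lem:straight}, normalized curves straighten in $\cH$. The next proposition is a variant of an argument in \cite{CE15}; compare the martingale formulation in \cite{SW}.

\begin{proposition}\label{prop:inv}
If $z$ straightens, then for almost every $s$, every limit measure of $z(s)$ is $P$-invariant.
\end{proposition}

\begin{proof}
Let $f\in C_c(\mathfrak X)$ have a bounded derivative along horocycles. Let $r\in\R$, and put $\psi=f\circ u_r-f$. Fix $k\geq1$. For $s\in J\in\cJ_n$ define
\[
f_n(s)=\psi\big(u_{4^{n+k}(s-s_J)}\,g_{t_{n+k}}z(s_J)\big).
\]
By \eqref{eq:S}, $f_n(s)-\psi(g_{t_{n+k}}z(s))\to0$ uniformly.

On each $J$, the function $f_n$ has Lipschitz constant $O(4^{n+k})$, so Lemma~\ref{lem:lln} applies. Also $\E_nf_n$ is an average of $\psi$ over a horocycle arc of length $4^k$. Hence $|\E_nf_n|\leq2|r|4^{-k}\sup|f|$. Since $k$ is arbitrary,
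\[
\frac1N\sum_{n\leq N}\psi(g_{t_n}z(s))\longrightarrow0\qquad\text{for almost every }s .
\]

Let $r$ run over the rationals, and let $f$ run over a countable dense family. For almost every $s$, we find that every accumulation point $\mu'$ of $\frac1N\sum_{n\leq N}\delta_{g_{t_n}z(s)}$ is horocycle invariant. Each limit measure of $z(s)$ is the average of $g_\tau\mu'$ over $\tau\in[0,\log2]$, for some such $\mu'$. It is therefore horocycle invariant. It is clearly invariant under $g_t$.
\end{proof}

We can now invoke measure classification.

\begin{theorem}[{\cite[Theorem 1.4]{EM18}, \cite[Proposition 2.16]{EMM15}}]\label{thm:EM}
Every ergodic $P$-invariant probability measure on $\cH$ equals $\nu_\cN$ for an affine invariant submanifold $\cN$. There are countably many such $\cN$.
\end{theorem}

By Propositions~\ref{prop:mass} and \ref{prop:inv}, for almost every $s$, each limit measure of $p(s)$ has the form
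\begin{equation}\label{eq:mixture}
\mu=\sum_\cN\alpha_\cN\,\nu_\cN,\qquad\alpha_\cN\geq0,\quad\sum_\cN\alpha_\cN=1 .
\end{equation}

\section{Trajectories near affine invariant submanifolds}\label{sec:avoid}

Fix an affine invariant submanifold $\cN$. The goal of this section is the following.

\begin{proposition}\label{prop:avoid}
For almost every $s$ with $p(s)\notin\cN$, every limit measure of $p(s)$ has $\alpha_\cN=0$.
\end{proposition}

\subsection{Sheets}
Let $\tN\subset\tH$ be the set of marked surfaces which lie over $\cN$ after rescaling. An affine invariant submanifold is properly immersed and locally linear. So in a small convex period chart, $\tN$ is a finite union of sets $\Phi^{-1}(L\oplus L)$, where the subspaces $L\subset H$ have a fixed dimension.

For a subspace $L$ of that dimension, let $\cN_L$ be the union of those connected components of $\Phi^{-1}(L\oplus L)$ that are contained in $\tN$. We call a non-empty $\cN_L$ a \emph{sheet}.

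By the local description, the points of $\Phi^{-1}(L\oplus L)$ near which this set lies in $\tN$ form an open and closed subset of it. Hence the sheets cover $\tN$ and form a locally finite family. In particular, there are countably many of them. Each sheet is $g_t$-invariant.

The set of vectors $w$ with $\|w\|_z<1$ and $\Phi(z)+w\in L\oplus L$ is convex, and its image under $\exp_z$ is connected. This gives the following property.
\begin{equation}\label{eq:convex}
\parbox{0.82\linewidth}{If $\exp_z(w)\in\cN_L$ for one $w$ with $\|w\|_z<1$, then the same holds for every $w$ with $\|w\|_z<1$ and $\Phi(z)+w\in L\oplus L$.}
\end{equation}

Let $|u|_{s,t,L}=\min_{l\in L}|u-l|_{p(s),t}$ be the quotient norm. Define the horizontal and vertical distances from $p_t(s)$ to $L$ by
\[
a_t=a_t(s,L)=e^{2t}\,|x(s)|_{s,t,L},\qquad b_t=b_t(s,L)=|y(s)|_{s,t,L}.
\]
These are the distances to $L$, in the norm $\|\cdot\|_{p_t(s)}$, of the two periods of $p_t(s)$. By \eqref{eq:mono}, $a_t$ is non-decreasing, $b_t$ is non-increasing, and $e^{2t}b_t$ is non-decreasing. These monotonicity properties remain valid while the trajectory is in the cusp.

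\begin{lemma}[Expansion]\label{lem:double}
There are constants $h,\delta_0>0$ and a compact set $O\subset\cH$ with $\nu_\cN(\operatorname{int}O)>0$, such that for all $s,t,L$,
\[
p_t(s)\in O\ \text{ and }\ a_t\leq\delta_0\qquad\Longrightarrow\qquad a_{t-h}\leq a_t/2 .
\]
\end{lemma}

\begin{proof}
Choose $z_0$ in the support of $\nu_\cN$ whose backward orbit is recurrent. Choose $C_0$ such that $|\langle u,v\rangle|\leq C_0\|u\|_z\|v\|_z$ for all $z$ near $z_0$.

Apply Lemma~\ref{lem:contract} to $z_0$ rotated by a right angle, and use the continuity of the norms. We obtain $h>0$ and a compact neighbourhood $O$ of $z_0$ such that, for $z\in O$ with periods $(X,Y)$,
\begin{equation}\label{eq:back}
\langle u,Y\rangle=0\qquad\Longrightarrow\qquad e^{-h}\|u\|_{g_{-h}z}\leq\frac{\|u\|_z}{4(1+C_0)} .
\end{equation}
We take $O$ inside the neighbourhood on which $C_0$ is valid, and put $\delta_0=1/(2C_0)$.

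Now let $z=p_t(s)\in O$, and choose $l\in L$ with $\|X-l\|_z=a_t\leq\delta_0$. Put $\vartheta=\langle X-l,Y\rangle$. Since $\|X\|_z,\|Y\|_z\leq1$, we have $|\vartheta|\leq C_0a_t\leq1/2$. The vector
\[
u=X-\frac{l}{1-\vartheta}=\frac{X-l-\vartheta X}{1-\vartheta}
\]
satisfies $\langle u,Y\rangle=0$ and $\|u\|_z\leq2(1+C_0)a_t$. Hence \eqref{eq:back} gives $a_{t-h}\leq e^{-h}\|u\|_{g_{-h}z}\leq a_t/2$.
\end{proof}

\subsection{Transversality at entry}
The next lemma is where the relation $y=x'$ is used. Let $n\geq n_*$ and $J\in\cJ_n$. For each subspace $L$, choose a point $s_{J,L}\in\overline J$ at which the function $s'\mapsto|x(s')|_{s_J,t_n,L}$ is minimal.

\begin{lemma}\label{lem:transverse}
There is an absolute constant $\kappa>0$ with the following property. If $s\in J\in\cJ_n$, and if $b_{t_{n'}}(s,L)>1/8$ for some $n'$ with $0\leq n'\leq n$, then
\[
a_{t_n}(s,L)\geq\kappa\,4^{n'}\,|s-s_{J,L}| .
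\]
\end{lemma}

\begin{proof}
Write $s'=s_{J,L}$. By \eqref{eq:Taylor} and \eqref{eq:nstar},
\[
x(s')-x(s)=(s'-s)(y(s)+v),\qquad\|v\|_{p(s)}\leq1/16 .
\]
By \eqref{eq:mono}, $|v|_{p(s),t_{n'}}\leq1/16$ as well. Therefore $|x(s')-x(s)|_{s,t_{n'},L}\geq|s'-s|/16$. The second part of \eqref{eq:mono} now gives
\[
4^n\,|x(s')-x(s)|_{s,t_n,L}\geq4^{n'}|s'-s|/16 .
\]

By \eqref{eq:Lip} and \eqref{eq:nstar}, the norms $|\cdot|_{s,t_n,L}$ and $|\cdot|_{s_J,t_n,L}$ agree within a factor $e^2$. The choice of $s'$ thus gives $|x(s')|_{s,t_n,L}\leq e^4|x(s)|_{s,t_n,L}$. So the left side above is at most $(1+e^4)a_{t_n}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:avoid}}
If $x(s)\in L$ and $x'(s)\notin L$, then $s$ is an isolated solution of $x(s)\in L$. After discarding countably many parameters, we may therefore assume that for every sheet $\cN_L$,
\begin{equation}\label{eq:tangent}
x(s)\in L\quad\Longrightarrow\quad y(s)\in L .
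\end{equation}

Fix a compact set $K\subset\cH$ containing $g_\tau O$ for all $\tau\in[-1,0]$. Fix also $0<\delta\leq\min(\delta_0,1/32)$. For a parameter $s$ with $p(s)\notin\cN$, let
\[
\cT=\big\{t\geq t_{n_*}:\ p_t(s)\in O,\ \text{ and }\exp_{p_t(s)}(w)\in\tN\text{ for some }\|w\|_{p_t(s)}<\delta\big\}.
\]
The second condition holds on a neighbourhood of $\cN$. Hence every limit measure $\mu$ of $p(s)$ satisfies
\begin{equation}\label{eq:density}
\alpha_\cN\,\nu_\cN(\operatorname{int}O)\leq\mu(\cN\cap\operatorname{int}O)\leq\limsup_{T\to\infty}\frac{|\cT\cap[0,T]|}{T}.
\end{equation}
We show that the right side can be made arbitrarily small.

\medskip
\emph{Step 1: entry times.} For each $t\in\cT$, choose a subspace $L=L(t)$ such that the point $\exp_{p_t(s)}(w)$ above lies in $\cN_L$. Then $a_t,b_t\leq\delta$.

We have $x(s)\notin L$. Otherwise both periods of $p(s)$ would lie in $L$, by \eqref{eq:tangent}. Then \eqref{eq:convex}, applied with $w=0$, would give $p_t(s)\in\cN_L$, contrary to $p(s)\notin\cN$.

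Call an integer $n\geq n_*$ a \emph{return} if $p_{t_n}(s)\in K$. Define the \emph{entry time} $n(t)$ to be the least return $n$ with $b_{t_n}(s,L)\leq1/8$. The integer $n=\lfloor t/\log2\rfloor$ is a return, and it satisfies $b_{t_n}\leq4\delta\leq1/8$. So $n(t)$ exists, and $t_{n(t)}\leq t$.

\medskip
\emph{Step 2: boundedly many sheets can enter at a given time.} Let $J\in\cJ_n$. If $p_{t_n}(J)$ meets $K$, let $\cL(J)$ be the set of $L$ such that $\cN_L$ meets the closed ball of radius $3$ about $p_{t_n}(s_J)$. Otherwise let $\cL(J)$ be empty. Closed balls are compact, and the family of sheets is locally finite and equivariant. Hence, by \eqref{eq:nstar}, $\#\cL(J)\leq m$ for a constant $m=m(K,\cN)$. The list $\cL(J)$ depends on $J$ but not on $s$.

We claim that if $n=n(t)$ and $s\in J\in\cJ_n$, then $L(t)\in\cL(J)$. Write $(x,y)$ for the periods of $p(s)$. Choose $l_1,l_2\in L$ with
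\[
e^{2t}|x-l_1|_{p(s),t}\leq\delta,\qquad|y-l_2|_{p(s),t_n}\leq1/8 .
\]
By \eqref{eq:mono}, the vector
\[
w_\tau=\big(e^\tau(l_1-x),\ e^{-\tau}(l_2-y)\big)
\]
has norm at most $1/4$ at $p_\tau(s)$, for every $\tau\in[t_n,t]$. By \eqref{eq:convex}, $\exp_{p_t(s)}(w_t)\in\cN_L$. By \eqref{eq:equiv} and the invariance of the sheet, $\exp_{p_{t_n}(s)}(w_{t_n})\in\cN_L$.

This last point is within distance one of $p_{t_n}(s)$, by Lemma~\ref{lem:exp}. So it is within distance three of $p_{t_n}(s_J)$, which proves the claim.

\medskip
\emph{Step 3: the time spent near one sheet.} Let $t\in\cT$, and put $n=n(t)$ and $L=L(t)$. Consider the compact set
\[
A=\{\tau\in[t_n,t]:p_\tau(s)\in O\}.
\]
Let $\tau_1=\min A$, and let $\tau_{i+1}$ be the least element of $A$ with $\tau_{i+1}\geq\tau_i+h$. Continue for as long as possible, obtaining $\tau_1,\dots,\tau_j$. Then $|A|\leq jh$.

We have $a_\tau\leq a_t\leq\delta$ on $[t_n,t]$. Lemma~\ref{lem:double} therefore gives $a_{\tau_i}\leq a_{\tau_{i+1}-h}\leq a_{\tau_{i+1}}/2$. It follows that $a_{t_n}\leq2^{1-j}\delta$, and so
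\begin{equation}\label{eq:stretch}
|A|\leq h\big(1+\log_2(\delta/a_{t_n}(s,L))\big).
\end{equation}

Suppose first that $n$ is the first return. There are finitely many possibilities for $L$ by Step 2, and each has $a_{t_n}>0$ by Step 1. So the times $t\in\cT$ with this entry time have finite total measure.

Otherwise, let $n^-$ be the preceding return. The minimality of $n(t)$ gives $b_{t_{n^-}}>1/8$. Put $\delta'=8\delta/\kappa$, and define
\[
f_n(s)=\sum_{L\in\cL(J)}\log_2^+\frac{\delta'}{4^n|s-s_{J,L}|}\qquad(s\in J\in\cJ_n).
\]
By Lemma~\ref{lem:transverse} with $n'=n^-$, and by Step 2, the right side of \eqref{eq:stretch} is at most
\begin{equation}\label{eq:cost}
h\big(2(n-n^--1)+f_n(s)\big).
\end{equation}
This bound does not depend on $t$. Moreover, $A$ contains every $t'\in\cT$ with $t'\leq t$ and $n(t')=n$. Hence \eqref{eq:cost} bounds the outer measure of $\{t\in\cT:n(t)=n\}$.

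The number $n-n^--1$ counts the integers between two consecutive returns. Summing over the returns $n\leq N$, we obtain
\begin{equation}\label{eq:total}
|\cT\cap[0,t_N]|\leq O_s(1)+2h\,\#\{n\leq N:p_{t_n}(s)\notin K\}+h\sum_{n_*\leq n\leq N}f_n(s).
\end{equation}

\medskip
\emph{Step 4: conclusion.} Put $\varphi(z)=\log_2^+(\delta'/|z|)$. Then $\int_\R\varphi\leq3\delta'$, so $\E_nf_n\leq3m\delta'$. Furthermore,
\[
\int_\R|\varphi(z+r)-\varphi(z)|^2\dd z\leq\int_\R\big(\log_2|1+r/z|\big)^2\dd z=O(|r|).
\]
Hence $\|f_n-\E_{n+k}f_n\|_2=O(m2^{-k})$. By Lemma~\ref{lem:lln}, for almost every $s$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n_*\leq n\leq N}f_n(s)\leq3m\delta'.
\]

We may assume that this holds simultaneously for an exhausting sequence of sets $K$ and a sequence $\delta\to0$. We may also assume that $s$ satisfies Proposition~\ref{prop:mass}.

The constant $h$ depends on neither $K$ nor $\delta$. Given $\epsilon>0$, use Proposition~\ref{prop:mass} to choose $K$ such that the integers $n$ with $p_{t_n}(s)\notin K$ have upper density at most $\epsilon$. This fixes $m$. Then choose $\delta$ with $3m\delta'\leq\epsilon$. By \eqref{eq:total}, the upper density of $\cT$ is at most $3h\epsilon/\log2$. Letting $\epsilon\to0$ in \eqref{eq:density} gives $\alpha_\cN=0$.\qed

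\subsection{Proofs of the equidistribution results}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $s$ for which \eqref{eq:mixture} holds, and for which the conclusion of Proposition~\ref{prop:avoid} holds for each of the countably many $\cN$ not containing $p(s)$. Let $\cM=\overline{\SL_2(\R)p(s)}$.

Every limit measure $\mu$ of $p(s)$ is supported on $\cM$, so only submanifolds $\cN\subset\cM$ occur in \eqref{eq:mixture}. If $\cN\subsetneq\cM$, then $p(s)\notin\cN$, and hence $\alpha_\cN=0$. Thus $\mu=\nu_\cM$, and $p(s)$ is Birkhoff generic for $\cM$.

By the reduction in Section~\ref{sec:norm}, $q^*(s)$ is Birkhoff generic for $\cM(s)$ for almost every positive $s$. So is $q(s)$, by Lemma~\ref{lem:positive}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:translates}]
We use the extremality argument of \cite{For21}. There are countably many $\cM$, so we may fix one and consider the set of positive $s$ with $\cM(s)=\cM$. Suppose that this set has positive measure. Let $\lambda_t$ be the image of its normalized Lebesgue measure under $s\mapsto g_tq(s)$.

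We first check that
\begin{equation}\label{eq:almostinv}
\lambda_t(f\circ u_r)-\lambda_t(f)\longrightarrow0\qquad(f\in C_c(\cH),\ r\in\R).
\end{equation}
By Lemma~\ref{lem:positive}(c) and dominated convergence, it suffices to treat a normalized curve $p$ with an integrable density on $[0,1]$. By Lemma~\ref{lem:straight}, $f(u_rp_t(s))=f(p_t(s+re^{-2t}))+o(1)$ for $0<s<1$. So \eqref{eq:almostinv} follows from the continuity of translation in $L^1$.

Put $f_R=\frac1R\int_0^Rf\circ u_r\dd r$. By \eqref{eq:almostinv} and Theorem~\ref{thm:main}(a),
\[
\limsup_{T\to\infty}\frac1T\int_0^T|\lambda_t(f)-\nu_\cM(f)|\dd t\leq\int|f_R-\nu_\cM(f)|\dd\nu_\cM .
\]
The horocycle flow is ergodic for $\nu_\cM$ by the Mautner phenomenon, so the right side tends to zero as $R\to\infty$.

Summing over $\cM$, we see that the absolute difference of the two integrals in the theorem tends to zero in Ces\`aro mean. It therefore tends to zero along a set of density one. A diagonal argument makes this set independent of $f$.
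\end{proof}

\section{Lyapunov exponents}\label{sec:Lyap}

\subsection{Reductions and known results}
The logarithm of the Hodge norm of a fixed class changes at rate at most one along $g_t$ \cite{For02}. A Birkhoff generic orbit visits a fixed compact set at times $\tau_j\to\infty$ with $\tau_{j+1}/\tau_j\to1$. It is therefore enough to compute the growth rates at these times, and there all continuous norms are comparable.

In particular, Oseledets genericity passes from a Birkhoff generic orbit to any orbit asymptotic to it. It can also be checked separately on the summands of a continuous invariant splitting.

Let $p$ be a normalized curve. By countability, it suffices to fix an affine invariant submanifold $\cM$ and one of its sheets $\cM_L$, and to consider the parameters $s$ for which $p(s)$ lies in $\cM_L$ and has orbit closure $\cM$.

Near one such parameter, replace $x$ by $\tilde x=\Pi x$, where $\Pi$ is a linear projection onto $L$. The periods $(\tilde x,\tilde x'/\langle\tilde x,\tilde x'\rangle)$ define a curve in $\cM_L$. It agrees with $p$ at all nearby parameters where $p(s)\in\cM_L$. After normalizing it, we may assume that the whole curve $p$ lies in $\cM_L$.

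We pass to a connected manifold $\cM'$, finite over $\cM$, on which the sheets are separated and the orbifold points are removed. The curve $p$ lifts to $\cM'$. The lift $\nu'$ of $\nu_\cM$ is ergodic for $g_t$.

From now on $x$ and $y$ denote absolute classes, and $\mathsf T=\R x+\R y$ is the tautological plane. The image $V_1$ of $L$ in $H^1(S;\R)$ is a flat symplectic subbundle over $\cM'$ \cite{AEM17}. Let $V_2$ be its symplectic complement, and put $V_0=V_1\cap\mathsf T^\perp$. Then
\[
H^1(S;\R)=\mathsf T\oplus V_0\oplus V_2 .
\]
The growth rates on $\mathsf T$ are $\pm1$ along every orbit.

The Zariski closure $G$ of the monodromy is reductive, and it acts on $V_1$ as the full symplectic group \cite{Fil17}. The corresponding factor of $G$ acts trivially on $V_2$, because the exponent $1$ is simple \cite{For02}. Eskin, Filip and Wright \cite{EFW18} proved that the algebraic hull of the cocycle is the stabilizer of $\mathsf T$ in $G$. Hence the hull is $\Sp(V_0)$ on $V_0$, and it is the Zariski closure of the monodromy on $V_2$.

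Call a bundle \emph{irreducible} if it has no proper non-zero $\nu'$-measurable $\SL_2(\R)$-invariant subbundle. The results just quoted give the following.
\begin{enumerate}[(i)]
\item The Lefschetz components of $\bigwedge^kV_0$ are irreducible.
\item The bundle $\bigwedge^kV_2$ is a direct sum of flat irreducible subbundles.
\end{enumerate}

We also need a theorem of Bonatti, Eskin and Wilkinson.

\begin{theorem}[\cite{BEW20}]\label{thm:BEW}
Let $W$ be an irreducible $\SL_2(\R)$-equivariant vector bundle over $(\cM',\nu')$ whose cocycle is log-integrable. Then every $P$-invariant probability measure on $\mathbb P(W)$ projecting to $\nu'$ is carried by the top Lyapunov subspace.
\end{theorem}

\subsection{Lifting the curve}

\begin{lemma}\label{lem:lift}
Let $W$ be one of the irreducible bundles in (i) or (ii). Then $p$ has a lift $s\mapsto(p(s),[w(s)])$ to $\mathbb P(W)$ which straightens.
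\end{lemma}

\begin{proof}
In case (ii), take $w(s)$ to be constant in the marking, and apply Lemma~\ref{lem:straight}.

In case (i), let $\Theta(s)\in\Sp(V_1)$ solve
\[
\Theta'=B(s)\Theta,\qquad\Theta(0)=\mathrm{Id},\qquad B(s)v=\langle v,y(s)\rangle\,y(s).
\]
Since $B(s)x(s)=y(s)=x'(s)$, we have $\Theta(s)x(0)=x(s)$. The map $v\mapsto v-\langle v,y\rangle x$ identifies $(V_1\cap x^\perp)/\R x$ with $V_0$. So $\Theta(s')\Theta(s)^{-1}$ induces symplectic isomorphisms
\[
\Theta_{s,s'}\colon V_0(p(s))\longrightarrow V_0(p(s')),
\]
which are compatible with composition. They preserve the Lefschetz components. Choose a non-zero $w(0)\in W$, and transport it by $\Theta_{0,s}$ to obtain $w(s)$.

We verify \eqref{eq:S}. Both terms there vanish unless $p_t(s)$ lies in a compact set depending on $f$ and $R$, so we assume that it does. Let $(X,Y)$ be the periods of $p_t(s)$, and measure errors in the norm at $p_t(s)$. By \eqref{eq:mono} and \eqref{eq:Taylor}, for $|\xi|\leq Re^{-2t}$,
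\[
e^{-t}y(s+\xi)=Y+o(1),\qquad e^tx(s+\xi)=X+e^{2t}\xi\,Y+o(1).
\]
Hence $e^{-2t}B(s+\xi)=B_Y+o(1)$, where $B_Yv=\langle v,Y\rangle Y$. Integrating the differential equation gives
\[
\Theta(s+\xi)\Theta(s)^{-1}=\exp(e^{2t}\xi B_Y)+o(1).
\]

The operator $B_Y$ vanishes on $V_0(p(s))$. So $\Theta_{s,s+\xi}v=v+o(1)$ for unit vectors $v\in V_0(p(s))$. Therefore $[w(s+\xi)]$ is within $o(1)$ of $[w(s)]$ in the norm at time $t$. Together with Lemma~\ref{lem:straight}, this proves \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $V$ be $V_0$ or $V_2$. Let $\Lambda_k$ be the sum of the $k$ largest exponents of $\nu'$ on $V$. Let $F_t(z)$ be the logarithm of the operator norm of the cocycle on $\bigwedge^kV$, taken from $z$ to $g_tz$ in the Hodge norms. It suffices to show that $F_T(p(s))/T\to\Lambda_k$ for each $k$, at almost every parameter under consideration.

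Choose a summand $W$ in (i) or (ii) whose top exponent is $\Lambda_k$, and lift the curve by Lemma~\ref{lem:lift}. By Proposition~\ref{prop:inv} and Theorem~\ref{thm:main}(a), for almost every such $s$, each limit measure $\hat\mu$ of the lifted point is a $P$-invariant probability measure lying over $\nu_\cM$. Its projection to $\cM'$ is invariant and absolutely continuous with respect to $\nu'$, and hence equals $\nu'$.

For the lower bound, note that $\hat\mu$ is carried by the top Lyapunov subspace, by Theorem~\ref{thm:BEW}. Using Hodge norms, consider the bounded continuous function
\[
(z,[w])\longmapsto\log\big(\|w\|_{g_1z}/\|w\|_z\big).
\]
Its integral with respect to every such $\hat\mu$ is $\Lambda_k$. Averaging it along the lifted orbit gives $T^{-1}\log\|w(s)\|_{p_T(s)}\to\Lambda_k$. Thus $\liminf F_T(p(s))/T\geq\Lambda_k$.

For the upper bound, fix $\tau>0$. Subadditivity gives
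\[
F_T(p(s))\leq\frac1\tau\int_0^TF_\tau(p_t(s))\dd t+O(\tau).
\]
The function $F_\tau$ is bounded and continuous. So $\limsup F_T(p(s))/T\leq\tau^{-1}\int F_\tau\dd\nu'$, and this tends to $\Lambda_k$ as $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
Take the subspaces $L$ attached to the sheets of all affine invariant submanifolds $\cN\subsetneq\cH$. They are proper, and there are countably many. If $\cM(s)\neq\cH$, then $q^*(s)$ lies in one of these sheets, and so $x(s)$ lies in the corresponding $L$. The corollary now follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Interval exchanges}\label{sec:iet}

\begin{proof}[Proof of Theorem~\ref{thm:iet}]
The sides of the polygon form a basis of relative homology, so $H=\R^k$. Fix $\tau_0\in\mathcal C_\pi$, and consider the $C^1$ curve
\[
q(s)=q\big(\lambda(s),\ \tau_0/\langle\lambda(s),\tau_0\rangle\big).
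\]
Suppose that $\lambda'(s)\in\pm\tau_1+\R\lambda(s)$ with $\tau_1\in\mathcal C_\pi$. Then $c(s)=\pm\langle\lambda(s),\tau_1\rangle\neq0$. Hence
\[
\lambda'(s)/c(s)=\tau_2+\gamma\lambda(s)\qquad\text{for some }\tau_2\in\mathcal C_\pi,\ \gamma\in\R .
\]
The cone $\mathcal C_\pi$ is convex. For $r\in[0,1]$, apply the shear $(x,y)\mapsto(x,y+r\gamma x)$ to the surface
\[
q\big(\lambda(s),\ (1-r)\tau_0/\langle\lambda(s),\tau_0\rangle+r\tau_2\big).
\]
This path is the lift required in Definition~\ref{def:positive}. So (A) implies that almost every $s$ is positive.

By (B) and Corollary~\ref{cor:full}, almost every $q(s)$ is Birkhoff and Oseledets generic for $\cH_\pi$. Any other suspension of $\lambda(s)$ of area one is joined to $q(s)$ by a segment with constant horizontal periods. By Lemma~\ref{lem:positive}(c), it is generic too.

A generic forward orbit accumulates at every point of $\cH_\pi$. In particular it accumulates at a surface realizing the maximum $\Delta(\cH_\pi)$. Hence, for each $\Delta<\Delta(\cH_\pi)$, the system \eqref{eq:Dirichlet} is insoluble for arbitrarily large $Q=e^t$.

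Finally, let $\lambda(s)=(s,\dots,s^k)$ and $\pi(i)=k+1-i$. A non-zero polynomial has finitely many roots, so (B) holds. Put
\[
\bar m=\frac{\sum_i i\,s^i}{\sum_i s^i},\qquad\tau=\bar m\,\lambda(s)-s\lambda'(s),
\]
so that $\tau_i=(\bar m-i)s^i$. These numbers sum to zero and change sign once, from positive to negative. Hence all proper initial sums are positive, and all proper final sums are negative. This says that $\tau\in\mathcal C_\pi$, which gives (A).
\end{proof}

\end{document}
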